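\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\RP}{\mathbf{R}P}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Multiple points of maps on $\RP^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\mu(d,c)$ be the least $m$ for which some continuous map
$\RP^d\to\R^{d+c}$ is at most $m$--to--one. With no restriction on $d$ we
prove that: (1) if $q$ is a power of two then $\mu(d,c)\geq q$ for
$c\leq d/(q-1)-O(\log q\log d)$, which is best possible apart from the error
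term; (2) $\mu(d,c)$ has order $1+d/c$ whenever $c\geq(\log_2 d)^2$;
(3) every map from $\RP^d$ to $\R^d$ or $S^d$ has a fibre with
$\Omega(d/\log^2d)$ points; and (4) every convex body in $\R^d$ has
$\Omega(d/\log^2 d)$ hyperplane sections with a common centroid, and as many
affine diameters with a common midpoint. The last two results come within a
factor $O(\log^2 d)$ of the linear bounds asked for by Karasev and by
Gr\"unbaum. The bounds previously known to hold in all dimensions were
constants.
\end{abstract}

\section{Introduction}

\subsection{The multiplicity of a map}

A \emph{$q$--fold point} of a continuous map is a set of $q$ distinct points
with the same image, and the \emph{multiplicity} of the map is the supremum of
those $q$ for which it has one. We ask how small the multiplicity of a map
from a closed smooth $d$--manifold to $\R^{d+c}$ can be.

When $c\geq1$ general position gives an upper bound. By multijet
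transversality~\cite[chapter II]{gg} the $q$--fold points of a generic smooth
map form a manifold of dimension $d-(q-1)c$, so its multiplicity is at most
$1+d/c$. When $c=0$ this argument says nothing, but
Gromov~\cite[page 447]{gromov} showed that multiplicity at most $4d$ can
always be achieved.

Lower bounds depend on the manifold, and as in the immersion problem the basic
test case is real projective space. For $d\geq 2$ and $c\geq0$ we write
\[
\mu(d,c)=\text{the least multiplicity of a continuous map }\RP^d\to\R^{d+c}.
\]
Since $\RP^d$ parametrises both the lines and the hyperplanes through a point
of $\R^{d+1}$, lower bounds for $\mu$ also force coincidences among the chords
and sections of a convex body.

\subsection{Earlier and new results on $\mu(d,c)$}

For double points it has long been known that general position is nearly
optimal in every dimension. Let $\alpha(m)$ be the number of ones in the
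binary expansion of $m$.

\begin{theorem}[Davis~\cite{davis}]\label{th.davis}
$\RP^{2(m+\alpha(m)-1)}$ does not immerse in $\R^{4m-2\alpha(m)}$.
\end{theorem}

Davis's proof builds on work of Astey~\cite{astey}, and finds a nonzero Euler
class in the Brown--Peterson cohomology of a product of two projective spaces.
For higher multiplicities comparable results have been available only in
special dimensions.

\begin{theorem}[Karasev~\cite{karasev1}]\label{th.karasev}
If $d+c=2^l-2$, and $q$ is a power of two with $q(c+1)<2^l-1$, then
$\mu(d,c)\geq q$.
\end{theorem}

The obstruction here is a polynomial in the Stiefel--Whitney classes, and
Blagojevi\'c and Karasev~\cite{bk} have developed such obstructions for
general manifolds. Their strength depends on the binary expansion of $d$. They
give $\mu(d,0)\geq d/2+1$ for $d=2^l-2$, but for $d=2^l-1$ all the
Stiefel--Whitney classes of $\RP^d$ in positive degree vanish, and they give
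nothing. Karasev~\cite{karasev2} poses the problem of finding lower bounds in
codimension zero for the remaining dimensions. He singles out $d=2^l-1$, where
he records only the bound $2$, and suggests that there should be a bound
linear in $d$. As far as we know it has been open even whether $\mu(d,0)$
tends to infinity.

Our main result is an analogue of Theorem~\ref{th.davis} for every power of
two. Throughout, $\ell=\lfloor\log_2d\rfloor$.

\begin{theorem}\label{th.main}
Let $q=2^j\geq2$ and suppose that
\[
(q-1)(c+6j\ell+6)\leq d.
\]
Then every continuous map $\RP^d\to\R^{d+c}$ has a $q$--fold point. It may be
found in a compact set of $q$--tuples of distinct points that depends only on
$d$ and $q$.
\end{theorem}

A generic map has no $q$--fold point once $(q-1)c>d$, so this locates the
codimension at which such points become avoidable to within $6j\ell+6$. In
terms of $\mu$ we obtain the following.

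\begin{theorem}\label{th.order}
For $c\geq1$ we have
\[
\frac12\Bigl(1+\frac{d}{c+6\ell^2+6}\Bigr)<\mu(d,c)\leq1+\frac dc ,
\]
so $\mu(d,c)$ has order $1+d/c$ uniformly for $c\geq\ell^2$. If $q=2^j\geq 2$
and $d/q<c\leq d/(q-1)-6j\ell-6$ then $\mu(d,c)=q$.
\end{theorem}

Turning to Karasev's problem, put
\[
N(d)=\frac{d}{12(\log_2d)^2+14}.
\]

\begin{theorem}\label{th.equidim}
Every continuous map from $\RP^d$ to $\R^d$, $S^d$ or $\R^{d+1}$ has
multiplicity greater than $N(d)$. In particular $\mu(d,0)=d^{1-o(1)}$ as
$d\to\infty$.
\end{theorem}

Karasev's motivation came from two questions of
Gr\"unbaum~\cite{grunbaum61,grunbaum63} about a convex body $K\subseteq\R^d$.
Must some point be the centroid of $d+1$ hyperplane sections of $K$? Must some
point lie on $d+1$ affine diameters? Here an \emph{affine diameter} is a chord
that is at least as long as every parallel chord. The best bounds we know of
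that hold for all $d\geq3$ are four sections, due to Pat\'akov\'a, Tancer and
Wagner~\cite{ptw}, and three diameters, due to Kosi\'nski~\cite{kosinski}.
Karasev~\cite{karasev2} related both questions to the multiplicity of maps on
projective space, which gives more in special dimensions. Following his
approach we prove:

\begin{theorem}\label{th.convex}
Let $K\subseteq\R^d$, $d\geq3$, be a convex body and $o$ an interior point.
There are more than $N(d)$ hyperplanes through $o$ whose intersections with
$K$ all have the same centroid, and there are more than $N(d)$ affine
diameters of $K$ with the same midpoint.
\end{theorem}

\begin{remark}
We do not prove the linear bound suggested by Karasev, nor Gr\"unbaum's bound
$d+1$. Theorems~\ref{th.equidim} and~\ref{th.convex} fall short of these by a
factor of order $\log^2d$. We show in section~\ref{general.sec} that our
criterion cannot remove this factor when $d+1$ is a power of two.
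\end{remark}

\subsection{Notation and quoted results}\label{notation.sec}

Fix $j\geq1$ and $q=2^j$. Let $e_0,\ldots,e_j$ be the standard basis of
$\F_2^{j+1}$, and let $V_t$ be the span of $e_1,\ldots,e_t$, so that $V_0=0$.
Let $T=(S^1)^{j+1}$, with coordinate characters $\lambda_0,\ldots,\lambda_j$,
and let $G=\{\pm1\}^{j+1}\subseteq T$. For $v\in\F_2^{j+1}$ let $\lambda^v$ be
the product of those $\lambda_i$ with $v_i=1$. We will use the complex
representations
\[
\omega_0=\lambda_0,\qquad
\omega_t=\bigoplus_{v\in V_{t-1}}\lambda^{e_0+e_t+v},\qquad
\zeta_t=\bigoplus_{v\in V_{t-1}}\lambda^{e_t+v}\qquad(1\leq t\leq j)
\]
of $T$. The unit sphere of a representation $\rho$ is $S(\rho)$, and the sum
of $s$ copies of $\rho$ is $s\rho$. For elements of a ring, $a\sim b$ means
that $a$ is a unit times $b$.

Let $E$ be Morava $E$--theory for a formal group of height $j+1$ over
$\bar\F_2$. By the Goerss--Hopkins--Miller theorem~\cite{gh} it is a
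commutative $S$--algebra in the sense of~\cite{ekmm}. Its homotopy is
$2$--periodic and vanishes in odd degrees, the ring
$E^0=W(\bar\F_2)[[u_1,\ldots,u_j]]$ is regular and local, and its formal group
law $F$ is a universal deformation. We use periodicity to put Thom classes and
Euler classes in degree zero. Then
\[
E^0(BT)=E^0[[x_0,\ldots,x_j]],\qquad x_i=e(\lambda_i),
\]
and $E^*(BT)$ vanishes in odd degrees. Our other tool is the ring of level
structures on $F$.

\begin{theorem}[Drinfeld~{\cite[Proposition 4.3]{drinfeld}}]
\label{th.drinfeld}
There is a finite local $E^0$--algebra $(D,\m)$ with residue field
$\bar\F_2$, and a homomorphism $\phi\colon\F_2^{j+1}\to(\m,+_F)$, such that
$D$ is regular of dimension $j+1$, the elements $\phi(e_0),\ldots,\phi(e_j)$
generate $\m$, and $\prod_v(X-\phi(v))$ divides $[2]_F(X)$ in $D[[X]]$.
\end{theorem}

Both series have Weierstrass degree $2^{j+1}$, so their quotient is a unit.
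Comparing coefficients of $X$ gives
\begin{equation}\label{two.eq}
2\sim\prod_{v\neq0}\phi(v).
\end{equation}
Sending $x_i$ to $\phi(e_i)$ defines a surjection $E^0(BT)\to D$ that takes
$e(\lambda^v)$ to $\phi(v)$ and $e(\lambda_i^2)$ to zero. We write $W_t$ and
$Z_t$ for the images of $e(\omega_t)$ and $e(\zeta_t)$:
\[
W_0=\phi(e_0),\qquad
W_t=\prod_{v\in V_{t-1}}\phi(e_0+e_t+v),\qquad
Z_t=\prod_{v\in V_{t-1}}\phi(e_t+v).
\]
The use of level structures to study the $E$--cohomology of abelian groups is
developed by Greenlees and Strickland~\cite{gs}. The corresponding structure
in Brown--Peterson homology was found by Johnson and Wilson~\cite{jw}.

\section{A map of low multiplicity forces an Euler class to vanish}

\subsection{Outline}

In this section and the next we work with an odd dimensional projective space
and an even codimension. Fix $s\geq1$ and $a\geq0$, and let
\[
f\colon\RP^{2s-1}\to\R^{2s-1+2a}
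\]
be continuous. If $f$ has no $q$--fold point we will construct a nowhere zero
equivariant map on a product of spheres, and deduce a relation in $D$.
Section~\ref{algebra.sec} shows that this relation fails when $s$ is large
enough.

Regard $\RP^{2s-1}$ as the space of real lines in $\C^s$, and define
\[
\hat f\colon\C^s\setminus\{0\}\to\R^{2s-1+2a}\times\R=\C^{s+a},\qquad
\hat f(x)=\bigl(f([x]),|x|\bigr).
\]
Note that $\hat f(-x)=\hat f(x)$.

\subsection{Configurations from a product of spheres}

Consider first $q=2$. For unit vectors $u,h\in\C^s$ form the difference
\[
\hat f(u+h/3)-\hat f(u-h/3).
\]
This is unchanged by $(u,h)\mapsto(-u,-h)$ and is negated by
$(u,h)\mapsto(u,-h)$. If it vanishes then $u\pm h/3$ have the same length and
are neither equal nor opposite, so they give a double point of $f$.

To obtain $2^j$ points we split each point in two repeatedly, at smaller and
smaller scales. These are the configurations of Hung~\cite{hung} used by
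Karasev~\cite{karasev1}, and their symmetry group is an iterated wreath
product. We want to work with the abelian group $G$ instead, so we allow the
splittings at a given scale to have unequal lengths, and add equations that
make them equal. Extra equations are used in a similar way in the constraint
method of~\cite{bfz}. Let
\[
X=\prod_{t=0}^jS(s\omega_t),\qquad
\rho=\bigoplus_{t=1}^j(s+a+j-t)\zeta_t .
\]

\begin{lemma}\label{test.lem}
There is a compact set $C$ of $q$--tuples of distinct points of $\RP^{2s-1}$,
depending only on $s$ and $q$, with the following property. If no member of
$C$ is a $q$--fold point of $f$, then there is a $G$--map
$X\to\rho\setminus\{0\}$.
\end{lemma}

\begin{proof}
Let $g=(g_0,\ldots,g_j)\in G$ act on complex functions of
$\eps\in\{\pm1\}^j$ by the substitution $\eps_t\mapsto g_t\eps_t$. Taking the
monomials in the $\eps_t$ as a basis identifies $\zeta_t|_G$ with the space of
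functions that depend only on $\eps_1,\ldots,\eps_t$ and are odd in $\eps_t$.
Then $\zeta_1\oplus\cdots\oplus\zeta_t$ consists of the functions of
$\eps_1,\ldots,\eps_t$ with mean zero. For $t\geq1$ the representation
$\omega_t|_G$ is $\zeta_t|_G$ twisted by the sign $g_0$.

A point of $X$ is therefore a tuple $(u,h_1,\ldots,h_j)$, where $u\in\C^s$ is
a unit vector and $h_t$ is a $\C^s$--valued function of
$\eps_1,\ldots,\eps_t$, odd in $\eps_t$, such that $|h_t|^2$ has mean $1$. The
function $|h_t|^2$ depends only on $\eps_1,\ldots,\eps_{t-1}$, so it is at
most $2^{t-1}$. Put
\[
P(\eps)=u+\sum_{t=1}^j3^{-t}h_t(\eps).
\]
Since $\sum_t3^{-t}2^{(t-1)/2}<1$ we have $|P(\eps)-u|<1$. In particular no
$P(\eps)$ is zero and no two are opposite.

Define $\Psi\colon X\to\rho$ to have the components
\begin{align*}
\hat f\circ P-\operatorname{mean}(\hat f\circ P)
  &\in(s+a)(\zeta_1\oplus\cdots\oplus\zeta_j),\\
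|h_t|^2-1&\in\zeta_1\oplus\cdots\oplus\zeta_{t-1}\qquad(2\leq t\leq j).
\end{align*}
The summand $\zeta_t$ occurs $s+a+j-t$ times, as it should. The element $g$
takes $P(\eps)$ to $g_0P(g_1\eps_1,\ldots,g_j\eps_j)$, and $\hat f$ and the
norm are even, so $\Psi$ is $G$--equivariant.

Let $X'\subseteq X$ be the compact set on which every $|h_t|$ is identically
$1$ and $|P(\eps)|$ is independent of $\eps$. At a point of $X'$, if $\eps$
and $\eps'$ first differ in the $t$th place then
\[
|P(\eps)-P(\eps')|\geq2\cdot3^{-t}-2\sum_{i>t}3^{-i}>0.
\]
Thus the vectors $P(\eps)$ are distinct, of equal length and not opposite, and
so span $q$ distinct real lines. Let $C$ be the set of tuples $([P(\eps)])$
arising from $X'$. A zero of $\Psi$ lies in $X'$, and $f$ is constant on the
corresponding tuple. Under our hypothesis $\Psi$ therefore has no zero.
\end{proof}

\subsection{The Euler class in the ring of level structures}

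The Euler classes of the spheres we use need not form a regular sequence, so
the Gysin sequences do not immediately tell us which classes vanish on their
product. The following lemma gets round this. The argument with quotient
modules is the standard one from~\cite[chapter V]{ekmm}.

\begin{lemma}\label{kernel.lem}
Let $\rho_1,\ldots,\rho_r$ be complex representations of $T$ and let
$Y=\prod_iS(\rho_i)$. Let $J\subseteq E^0(BT)$ be an ideal that is generated
by a regular sequence and contains every $e(\rho_i)$. Then the kernel of
$E^0(BT)\to E^0(ET\times_TY)$ is contained in $J$.
\end{lemma}

\begin{proof}
Let $Y_i$ be the Borel construction on $S(\rho_1)\times\cdots\times S(\rho_i)$
and let $M_i$ be the function spectrum $E^{(Y_i)_+}$. These are modules over
the commutative $S$--algebra $R=M_0=E^{BT_+}$. Since $Y_i$ is a sphere bundle
over $Y_{i-1}$, the Thom isomorphism gives cofibre sequences of $R$--modules
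\begin{equation}\label{gysin.eq}
M_{i-1}\xrightarrow{\ e(\rho_i)\ }M_{i-1}\longrightarrow M_i .
\end{equation}

Let $b_1,\ldots,b_m$ be a regular sequence generating $J$. Write $R/b$ for the
cofibre of $b\colon R\to R$ and put $L=R/b_1\wedge_R\cdots\wedge_RR/b_m$, so
that $\pi_0L=E^0(BT)/J$. Multiplication by $b_i$ on $R/b_i$ is null on the
bottom cell, so it factors through an $R$--module map $\Sigma R\to R/b_i$.
This map is null: $\pi_1(R/b_i)=0$, because $\pi_*R$ is even and $b_i$ is a
nonzero element of the domain $\pi_0R$. Thus each $b_i$, and hence each
element of $J$, acts on $L$ by a null map.

After smashing~\eqref{gysin.eq} with $L$ its first map is therefore null, and
its second is a split monomorphism. It follows that
$\pi_0L\to\pi_0(L\wedge_RM_r)$ is injective. An element of $\pi_0R$ that dies
in $\pi_0M_r$ dies in $\pi_0(L\wedge_RM_r)$, hence in $\pi_0L$, and so lies in
$J$.
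\end{proof}

The associated graded ring $\gr D$ of the $\m$--adic filtration is the
polynomial ring $\bar\F_2[x_0,\ldots,x_j]$, and for $v\neq0$ the initial form
of $\phi(v)$ is $\sum_iv_ix_i$. So the initial form $\bar W_t$ of $W_t$ has
degree $d_t$, where
\[
d_0=1,\qquad d_t=2^{t-1}\quad(1\leq t\leq j),
\]
and it is congruent to $x_t^{d_t}$ modulo $(x_0,\ldots,x_{t-1})$. The only
common zero of $\bar W_0,\ldots,\bar W_j$ is thus the origin. They form a
homogeneous system of parameters for $\gr D$, and $W_0,\ldots,W_j$ form a
system of parameters for $D$.

\begin{corollary}\label{relation.cor}
If no member of $C$ is a $q$--fold point of $f$, then in $D$ we have
\begin{equation}\label{relation.eq}
\prod_{t=1}^jZ_t^{\,s+a+j-t}\in(W_0^s,\ldots,W_j^s).
\end{equation}
\end{corollary}

\begin{proof}
Since $X$ and $\rho$ carry actions of $T$, the map of Lemma~\ref{test.lem}
extends to a $T$--map to $\rho\setminus\{0\}$ from
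\[
Y=T\times_GX\cong(T/G)\times X
\cong\prod_{i=0}^jS(\lambda_i^2)\times\prod_{t=0}^jS(s\omega_t).
\]
Hence $e(\rho)$ vanishes in $E^0(ET\times_TY)$.

Let $J$ be the kernel of $E^0(BT)\to D/(W_0^s,\ldots,W_j^s)$. The map
$E^0(BT)\to D$ is a surjection of regular local rings, so its kernel is
generated by a regular sequence. The system of parameters $W_0^s,\ldots,W_j^s$
is a regular sequence in $D$. Together these show that $J$ is generated by a
regular sequence. It contains each $e(\lambda_i^2)$ and each $e(s\omega_t)$,
so $e(\rho)\in J$ by Lemma~\ref{kernel.lem}. This is~\eqref{relation.eq}.
\end{proof}

\section{The Euler class is detected by a product of binomial coefficients}
\label{algebra.sec}

\subsection{A polynomial model}

Relation~\eqref{relation.eq} is unaffected by units, and up to units the
formal group law can be removed from it entirely. Let $A=\Z[w_0,\ldots,w_j]$,
graded by $\deg w_t=d_t$, and put
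\[
z_t=w_t+w_0w_1\cdots w_{t-1},\qquad
\delta=w_0\cdots w_j\,z_1\cdots z_j,\qquad
I=(w_0^s,\ldots,w_j^s).
\]
The polynomials $z_1,\ldots,z_j$ and $\delta$ are homogeneous, since
$d_t=d_0+\cdots+d_{t-1}$.

\begin{lemma}\label{model.lem}
There is a ring homomorphism $\theta\colon A\to D$ with $\theta(w_t)\sim W_t$
and $\theta(z_t)\sim Z_t$ for all $t$. It satisfies $\theta(\delta)\sim2$.
\end{lemma}

\begin{proof}
Fix $t\geq1$ and let
\[
\Pi=W_0\cdots W_{t-1}=\prod_{v\in V_{t-1}}\phi(e_0+v).
\]
We claim that $Z_t-\Pi\sim W_t$. Consider
\[
Q(X)=\prod_{v\in V_{t-1}}\bigl(X+_F\phi(v)\bigr)\in D[[X]].
\]
The series $Q(X)-\Pi$ has Weierstrass degree $2^{t-1}$, and it vanishes at the
$2^{t-1}$ distinct elements $\phi(e_0+v)$, $v\in V_{t-1}$. As $D$ is a
complete local domain, Weierstrass preparation gives
\[
Q(X)-\Pi\sim\prod_{v\in V_{t-1}}\bigl(X-\phi(e_0+v)\bigr).
\]
Put $X=\phi(e_t)$. The left hand side becomes $Z_t-\Pi$. For any formal group
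law $x-y\sim x-_Fy$, so the factor $\phi(e_t)-\phi(e_0+v)$ on the right is a
unit times $\phi(e_0+e_t+v)$. This proves the claim.

Now set $\theta(w_0)=W_0$ and proceed by induction. Given that
$\theta(w_0\cdots w_{t-1})=\beta\Pi$ with $\beta$ a unit, set
$\theta(w_t)=\beta(Z_t-\Pi)$. Then $\theta(w_t)\sim W_t$ and
$\theta(z_t)=\beta Z_t$. Finally, each $\phi(v)$ with $v\neq0$ occurs exactly
once in $W_0\cdots W_jZ_1\cdots Z_j$, so $\theta(\delta)\sim2$
by~\eqref{two.eq}.
\end{proof}

\subsection{A divisibility criterion}

We first pass to initial forms, which gives information modulo $2$. The
relation $\theta(\delta)\sim2$ then lets us repeat the step as often as we
like.

\begin{lemma}\label{initial.lem}
If $H\in A$ is homogeneous and $\theta(H)\in\theta(I)D$, then $H\in I+2A$.
\end{lemma}

\begin{proof}
Let $\bar w_t\in\gr D$ be the initial form of $\theta(w_t)$, a nonzero scalar
multiple of $\bar W_t$. The $\bar w_t$ are a homogeneous system of parameters
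in a polynomial ring. So they are algebraically independent, $\gr D$ is free
over $B=\bar\F_2[\bar w_0,\ldots,\bar w_j]$, and
$\bar w_0^s,\ldots,\bar w_j^s$ is a regular sequence.

Let $n=\deg H$, so that $\theta(H)\in\m^n$. Write
\[
\theta(H)=\sum_tg_t\,\theta(w_t)^s\quad\text{with}\quad g_t\in\m^{\nu-sd_t},
\]
where $\m^i=D$ for $i\leq0$. By hypothesis this is possible with $\nu=0$. If
$\nu<n$ then the classes $\bar g_t\in\gr D$ of degree $\nu-sd_t$ satisfy
$\sum_t\bar g_t\bar w_t^s=0$. By regularity
$\bar g_t=\sum_i\bar b_{ti}\bar w_i^s$ for an alternating matrix of forms
$\bar b_{ti}$ of degree $\nu-sd_t-sd_i$. Lift this to an alternating matrix
$(b_{ti})$ over $D$, and replace $g_t$ by $g_t-\sum_ib_{ti}\theta(w_i)^s$. The
sum is unchanged and $\nu$ has increased by one.

We may therefore take $\nu=n$. Let $\bar H$ be the reduction of $H$ modulo
$2$. The class of $\theta(H)$ in $\m^n/\m^{n+1}$ is
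$\bar H(\bar w_0,\ldots,\bar w_j)\in B$, and we have shown that it lies in the
ideal of $\gr D$ generated by the $\bar w_t^s$. By faithful flatness it lies
in the ideal of $B$ that they generate. This says that $H\in I+2A$.
\end{proof}

\begin{corollary}\label{criterion.cor}
If~\eqref{relation.eq} holds, then for every $k\geq0$
\begin{equation}\label{criterion.eq}
(w_0\cdots w_j)^k\prod_{t=1}^jz_t^{\,s+a+j-t+k}\in I+2^{k+1}A.
\end{equation}
\end{corollary}

\begin{proof}
Let $H_0=\prod_tz_t^{s+a+j-t}$. Then $\theta(H_0)\in\theta(I)D$
by~\eqref{relation.eq} and Lemma~\ref{model.lem}. Suppose that $H_i$ is
homogeneous with $\theta(H_i)\in\theta(I)D$. By Lemma~\ref{initial.lem} we
have $H_i\equiv2H_i'$ modulo $I$ for some homogeneous $H_i'$. Put
$H_{i+1}=\delta H_i'$. Then
\[
\theta(H_{i+1})\sim\theta(2H_i')\in\theta(I)D,
\]
so the process continues. Modulo $I$ we have $\delta H_i\equiv2H_{i+1}$, and
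hence
\[
\delta^kH_0\equiv2^kH_k\equiv2^{k+1}H_k'.
\]
The polynomial in~\eqref{criterion.eq} is $\delta^kH_0$.
\end{proof}

\subsection{Double points on $\RP^{15}$}

Before the general calculation we look at a small case in which the
Stiefel--Whitney classes vanish. Take $j=1$, $s=8$ and $a=2$, so that
$I=(w_0^8,w_1^8)$. For $k=0$ the polynomial in~\eqref{criterion.eq} is
$(w_0+w_1)^{10}$. Its monomials outside $I$ have coefficients
$120,210,252,210,120$, which are all even, and there is no obstruction. For
$k=1$ it is $w_0w_1(w_0+w_1)^{11}$, in which $w_0^6w_1^7$ has coefficient
$\binom{11}{5}=462$. This is not divisible by $4$, and we recover the known
fact that $\RP^{15}$ does not embed in $\R^{19}$.

The general case works for the same reason. The divisibility demanded
by~\eqref{criterion.eq} grows linearly with $k$, while that of a binomial
coefficient is at most logarithmic in its entries.

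\subsection{The general case}\label{general.sec}

\begin{lemma}\label{coefficient.lem}
Suppose that $k\geq j\lfloor\log_2(2s-1)\rfloor$ and
\begin{equation}\label{room.eq}
(q-1)(a+2)+(2q-1)k-j\leq s-1.
\end{equation}
Then~\eqref{criterion.eq} is false.
\end{lemma}

\begin{proof}
Put $m_t=s+a+j-t+k$ and expand each factor as
\[
z_t^{m_t}=\sum_{n_t}\binom{m_t}{n_t}(w_0\cdots w_{t-1})^{n_t}w_t^{m_t-n_t}.
\]
Let $\sigma_t=\sum_{i>t}n_i$. In the term of~\eqref{criterion.eq} indexed by
$(n_1,\ldots,n_j)$ the exponent of $w_0$ is $k+\sigma_0$, and for $t\geq1$
that of $w_t$ is $k+m_t-n_t+\sigma_t$. These exponents determine
$n_j,n_{j-1},\ldots,n_1$ in turn. Different terms therefore give different
monomials, and the coefficient of this one is
\begin{equation}\label{product.eq}
\prod_{t=1}^j\binom{m_t}{n_t}.
\end{equation}

Choose $n_j,\ldots,n_1$ in turn so that $w_j,\ldots,w_1$ all have exponent
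$s-1$, that is,
\[
n_t=2k+a+1+j-t+\sigma_t .
\]
Then $\sigma_j=0$ and $\sigma_{t-1}=2\sigma_t+(2k+a+1+j-t)$. Since
$\sum_{t=1}^j2^{t-1}(j-t)=q-1-j$, we find that
\[
\sigma_0=\sum_{t=1}^j2^{t-1}(2k+a+1+j-t)=(q-1)(2k+a+2)-j.
\]
The exponent $k+\sigma_0$ of $w_0$ is thus the left hand side
of~\eqref{room.eq}, and our monomial lies outside $I$. Moreover
$0<n_t\leq\sigma_0<s\leq m_t$, so no factor of~\eqref{product.eq} is zero.

As $q-1\geq j$, inequality~\eqref{room.eq} gives $a+j+k\leq s-1$, so
$m_t\leq2s-1$. By Kummer's theorem the exponent of $2$ in $\binom mn$ is the
number of carries when $n$ and $m-n$ are added in base two, which is at most
$\lfloor\log_2m\rfloor$. The exponent of $2$ in~\eqref{product.eq} is
therefore at most $j\lfloor\log_2(2s-1)\rfloor\leq k$. We have found a
monomial outside $I$ whose coefficient is not divisible by $2^{k+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th.main}]
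Put $s=\lfloor(d+1)/2\rfloor$, $a=\lceil(c+1)/2\rceil$ and $k=j\ell$. Then
$2s-1\leq d\leq2s$ and $d+c\leq2s-1+2a$, so the given map restricts to a map
$f\colon\RP^{2s-1}\to\R^{2s-1+2a}$. We have $2a\leq c+2$ and
$4q-2\leq6(q-1)$. Twice the left hand side of~\eqref{room.eq} is therefore at
most
\[
(q-1)(c+6+6k)-2\leq d-2\leq2(s-1).
\]
By Lemma~\ref{coefficient.lem} and Corollary~\ref{criterion.cor},
relation~\eqref{relation.eq} fails. By Corollary~\ref{relation.cor} some
member of the compact set $C$ is a $q$--fold point of $f$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th.order} and~\ref{th.equidim}]
Let $q(d,c)\geq1$ be the largest power of two $q$ such that
$(q-1)(c+6\ell^2+6)\leq d$. By maximality
\begin{equation}\label{q.eq}
q(d,c)>\frac12\Bigl(1+\frac{d}{c+6\ell^2+6}\Bigr).
\end{equation}
If $q(d,c)=2^j\geq2$ then $2^j\leq1+d/6\leq d$, so $j\leq\ell$ and
Theorem~\ref{th.main} applies. In every case $\mu(d,c)\geq q(d,c)$. The upper
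bound in Theorem~\ref{th.order} is general position. For the last statement of
that theorem, Theorem~\ref{th.main} gives $\mu(d,c)\geq q$, while $c>d/q$
gives $\mu(d,c)<q+1$.

Both $\R^d$ and $S^d$ embed in $\R^{d+1}$, and $q(d,1)>N(d)$ by~\eqref{q.eq}.
Together with Gromov's bound $\mu(d,0)\leq4d$ this proves
Theorem~\ref{th.equidim}.
\end{proof}

\begin{remark}
When $s$ is a power of two, no other choice of $k$ or of monomial improves the
order of this bound. Any monomial of~\eqref{criterion.eq} outside $I$ has
$n_t>2k+\sigma_t$ and $\sigma_0<s$. It follows that $n_t<s/2^{t-1}$ and
$s>2k(q-1)$. It also has $m_t-n_t<s\leq m_t$, so adding $n_t$ to $m_t-n_t$
produces at least $t$ carries. Thus~\eqref{criterion.eq} can fail only if
$k\geq j(j+1)/2$, and then $s>(q-1)j^2$.
\end{remark}

\section{Coincidences in a convex body}

We finish by applying Theorem~\ref{th.main} to two maps $\RP^{d-1}\to\R^d$.

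\begin{proof}[Proof of Theorem~\ref{th.convex}]
Let $q=q(d-1,1)$. Then $q>N(d)$ by~\eqref{q.eq}. There is nothing to prove if
$q=1$, and otherwise Theorem~\ref{th.main} gives a $q$--fold point for every
continuous map $\RP^{d-1}\to\R^d$.

The hyperplanes $H$ through $o$ form a copy of $\RP^{d-1}$. In polar
coordinates about $o$, the volume and first moment of $K\cap H$ are integrals
over the unit sphere of $H$ of fixed continuous functions on $S^{d-1}$, since
the radial function of $K$ is continuous. The volume is positive, so the
centroid of $K\cap H$ depends continuously on $H$. A $q$--fold point of this
map gives the required sections.

For the second statement, note that the length of a longest chord of $K$ in a
given direction is the radial function of $K-K$. It is therefore positive, and
jointly continuous in the direction and in $K$, where convex bodies carry the
Hausdorff metric. In particular a limit of affine diameters of bodies
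converging to $K$ is an affine diameter of $K$.

Suppose first that $K$ is strictly convex. Then it has only one affine
diameter in each direction, because the average of two would have interior
endpoints and could be lengthened. By the previous paragraph and compactness
this chord depends continuously on its direction. Taking its midpoint defines
a continuous map $\RP^{d-1}\to\R^d$, and a $q$--fold point gives $q$ affine
diameters with distinct directions and a common midpoint.

In general choose strictly convex bodies $K_i$ converging to $K$, and $q$ such
diameters in each. By the last sentence of Theorem~\ref{th.main} we may take
their $q$--tuples of directions to lie in a fixed compact set of tuples of
distinct points. Along a subsequence the chords converge to affine diameters
of $K$ with a common midpoint, and their directions remain distinct.
\end{proof}

\end{document}
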